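\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theoremi}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\TR}{\overline{\operatorname{Tr}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}

\title[Yang--Mills holonomy along Brownian loops]{Yang--Mills holonomy along planar Brownian loops: renormalisation, and exact solution at large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every compact connected structure group, the Wilson loop expectations of the planar Yang--Mills field can be evaluated on almost every finite family of Brownian loops, after multiplication by an explicit power of the mesh. For the master field, we compute in closed form the Laplace transform of the mean of this renormalised Wilson loop. We also show that the two-point function of the weighted loop measure is meromorphic, and we identify it by means of the scalar 't~Hooft operator.
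\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The planar Yang--Mills field attaches a random element of a compact group $G$ to every sufficiently regular loop \cite{Driver,GKS}. We ask what remains of it when the loop is Brownian. The connection is then too rough for the holonomy to make sense. Sauzedde \cite{S1} avoided this obstruction by putting the curvature on the points of a Poisson process, and he obtained a $1$-stable limit for the Brownian holonomy. His charges, however, are much weaker than those which produce the Yang--Mills field: in his limit, smooth loops have trivial holonomy. Here we treat the Yang--Mills field itself.

The question comes from Symanzik's expansion \cite{Symanzik}, in which a scalar field coupled to a gauge field becomes a gas of Brownian paths weighted by Wilson loop expectations. For $G=U(1)$ the weight is an exponential of the integral of the squared winding number. This Amperean area is infinite \cite{Werner}, and it was renormalised by Sauzedde \cite{S2}, who leaves the non-abelian case open. Averages over the path in a fixed abelian field were studied by Albeverio and Kusuoka \cite{AK}, and the corresponding operator by Morin and Mouzard \cite{MM}. In all these works the logarithm of the holonomy is linear in a white noise. The non-abelian Yang--Mills--Higgs measure on the torus was recently built by Bringmann, Cao, Hairer and Zhao \cite{BCHZ}, through stochastic quantisation rather than through the loop expansion.

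Our first result constructs the weights for every compact connected group, almost surely in the trajectories. The holonomy along a polygon inscribed in a Brownian loop becomes Haar distributed. Each of its Fourier coefficients decays like an explicit power of the mesh, and the prefactor converges to a functional $\W$ of the loop.

We then solve the model for the master field, which is the large $N$ limit of the $U(N)$ field \cite{Levy}. The weighted loops then describe scalar chromodynamics with infinitely many colours. Following 't~Hooft's treatment of fermions \cite{tH}, Shei and Tsao \cite{ST} and Tomaras \cite{Tom} predicted that its masses are the eigenvalues of a singular integral operator. A formal derivation in the axial gauge, in the manner of Bars and Green \cite{BG}, is given by Ji, Liu and Zahed \cite{JLZ}. The idea of recovering such spectra from sums of Wilson loops is due to Strominger \cite{Strom}. We prove the prediction, starting from the Brownian definition, and we deduce a closed formula for the mean of $\W$. It is a scalar counterpart of Burkardt's formula for the quark condensate \cite{Burk}. The predicted operator turns out to cover only part of the admissible masses. The others lie on a second sheet of its parameter, of the kind explored in \cite{FLZ,Mesh}.

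\section{The model and the main results}

Let $G$ be a compact connected Lie group, with an invariant scalar product on its Lie algebra and an orthonormal basis $(e_a)$. Let $\rho$ be an irreducible unitary representation, and define $\lambda$ and $g$ by
\[\sum_a\rho(e_a)^2=-\lambda,\qquad g=\frac{\lambda}{4\pi}.\]
On a finite planar graph, the Yang--Mills field is the family of edge variables whose density with respect to the Haar measure is $\prod_FQ_{|F|}(\text{holonomy of }\partial F)$. Here $F$ runs over the bounded faces and $Q$ is the heat kernel of $G$. These laws are consistent and invariant under area-preserving affine maps. For a polygonal path $\gamma$, let $h(\gamma)$ be the image under $\rho$ of its holonomy, with $h(\gamma\gamma')=h(\gamma)h(\gamma')$. We write $\mathbf E$ for the expectation over the field, $\tr$ for the normalised trace, and $\tau=\mathbf E\tr$.

Take for $\rho$ the defining representation of $U(N)$, with scalar product $\frac N\lambda\operatorname{Tr}(A^*B)$. Then $\tau(h(\ell))$ converges as $N\to\infty$ for every polygonal loop $\ell$ \cite{Levy}. The limit is realised by unitaries $h(\ell)$ in a von Neumann algebra with a faithful tracial state $\tau$. This is the \emph{master field}.

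Our Brownian motions have generator $\Delta$ and are independent of the field, and $\E$ is the expectation over them. For a Brownian loop $X$ of duration $t$, let $X^n$ be the polygon with vertices $X_{jt2^{-n}}$.

\begin{theoremi}\label{th:1}
Let $X_1,\dots,X_l$ be independent Brownian loops of durations $t_1,\dots,t_l$, whose roots have bounded compactly supported densities. Let $\rho_1,\dots,\rho_l$ be irreducible representations of $G$, with associated $\lambda_i$ and $h_i$. Then
\[\W_n=\prod_{i=1}^l\Big(\frac{2^n}{t_i}\Big)^{\lambda_it_i/4\pi}\;\mathbf E\Big[\prod_{i=1}^l\tr h_i(X_i^n)\Big]\]
converges almost surely and in every $L^p$, $p<\infty$, to a random variable $\W$. The same is true, almost surely in the field, if $\mathbf E$ is replaced with $\E$.

For $l=1$ we have $\E[\W]>0$. In this case $\W_n$ also converges for the master field, to a variable with positive mean, and the limits $n\to\infty$ and $N\to\infty$ commute in $L^p$.
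\end{theoremi}

For one loop, $\W$ does not depend on the position of the root. We write $\E_t$ for the expectation over a loop of duration $t$ rooted at $0$.

The next two results concern the master field. For $0<b<\pi/2$, set $\alpha=b\tan b$ and
\[\beta(b)=\frac18\int_\R\frac{dy}{(\alpha+y\tanh y)\cosh^2y},\qquad
\zeta(b)=\zeta_0+\frac\lambda\pi\Big(\alpha+\frac18\int_\R\frac{\log(\alpha+y\tanh y)}{\cosh^2y}\,dy\Big).\]
We will see that these functions continue meromorphically to $(-\pi/2,\pi/2)$, with
\begin{equation}\label{eq:reflect}
\beta(b)=\beta(-b)+\frac{\pi}{2(b+\sin b\cos b)},\qquad \zeta(b)=\zeta(-b)+\frac\lambda2\tan b.
\end{equation}
We will also see that $1+\beta$ has a largest negative zero $b_c$, and that $\zeta$ increases on $(b_c,\pi/2)$ from $\zeta_c=\zeta(b_c)$ to $+\infty$.

\begin{theoremi}\label{th:2}
There is a constant $\zeta_0$, depending only on $\lambda$, such that the Laplace transform of $t\mapsto\E_t[\W]$ converges exactly on $(\zeta_c,\infty)$, and
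\[\int_0^\infty e^{-\zeta(b)t}\,\E_t[\W]\,dt=\frac{4\pi}{\lambda}\,\frac{\beta(b)}{1+\beta(b)},\qquad b_c<b<\frac\pi2.\]
\end{theoremi}

The constant $\zeta_0$ only reflects the freedom to multiply $\W$ by $e^{ct}$. The variable $\zeta$ is the renormalised squared mass of the scalar field. The two-point function of the squared modulus of this field is, in Fourier variables,
\[F(\zeta,k)=\int_0^\infty\frac{e^{-\zeta t}}{4\pi t}\,\E_t\Big[\W\int_0^te^{ik\cdot X_{t'}}dt'\Big]dt,\qquad k\in\R^2.\]
For $\alpha>0$, let $\mathcal H_\alpha$ be the Friedrichs extension in $L^2(0,1)$ of the quadratic form defined on $C_c^\infty(0,1)$ by
\[\mathcal H_\alpha\varphi(x)=\frac\lambda\pi\Big(\frac{\alpha\,\varphi(x)}{x(1-x)}-\mathrm{f.p.}\!\int_0^1\frac{(x+y)(2-x-y)}{4\sqrt{x(1-x)y(1-y)}}\,\frac{\varphi(y)\,dy}{(x-y)^2}\Big),\]
where f.p. is Hadamard's finite part. This is the operator of \cite{ST,Tom}. By Lemma \ref{le:hooft} below, it has an orthonormal basis of eigenfunctions $\varphi_j$, with positive eigenvalues $M_j^2\asymp j$. Put $\mathsf w(x)=(x(1-x))^{-1/2}$.

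\begin{theoremi}\label{th:3}
For every $\zeta>\zeta_c$, $F(\zeta,k)$ extends to a meromorphic function of $|k|^2\in\mathbb C$. For $0<b<\pi/2$ and $\alpha=b\tan b$,
\begin{equation}\label{eq:main}
F(\zeta(b),k)=\frac1{4\pi}\sum_{j\ge1}\frac{\langle\mathsf w,\varphi_j\rangle^2}{|k|^2+M_j^2}.
\end{equation}
\end{theoremi}

Without the weight $\W$, the function $F$ has a cut along $(-\infty,-4\zeta]$, produced by pairs of free particles. Its disappearance means that the charges are confined.

\subsection{Plan of the proof}
We never analyse the homotopy class of the path. A moment of $\W_n$ is a trace of a power of a transfer operator, built on independent copies of the field. In Section \ref{sec:comp} we show that two such operators, at comparable scales, differ at low energy by a constant. The argument is an expansion with a corrector, as in homogenisation, and it only involves small loops. On these the holonomy is almost abelian, so the constant can be computed from winding numbers. Theorem \ref{th:1} follows in Section \ref{sec:brown}, by a version of Nelson's argument \cite{Nelson}.

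In Section \ref{sec:lap}, the same comparison replaces the Brownian polygon with a path made of horizontal and vertical segments. Section \ref{sec:solv} solves that model in the axial gauge, in terms of a nonlinear gap equation. The solution is first obtained for a large bare mass, whereas renormalisation sends the bare mass to $-\infty$. Section \ref{sec:gap} covers the distance with a maximum principle.

The resulting formula hides the rotation invariance of $F$, which is obvious from the Brownian definition. In Section \ref{sec:boost} we use this invariance to send the spatial momentum to infinity, and $\mathcal H_\alpha$ appears. Section \ref{sec:end} concludes by analytic continuation in the mass.

\section{Comparing two random polygons}\label{sec:comp}

\subsection{Small loops}
We treat two cases together.

In the \emph{Yang--Mills case} we take $r$ independent copies of the field. A path is then an $r$-tuple $\gamma=(\gamma^i)$ of polygonal paths with common endpoints. Its holonomy $h(\gamma)$ is the tensor product of the holonomies of the $\gamma^i$, each in its own copy. An ordinary path is identified with the constant tuple. We let $\mathcal M$ be the algebra of bounded random matrices, with trace $\tau$.

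In the \emph{free case}, $r=1$ and $\mathcal M$ is the algebra of the master field.

We fix the gauge so that segments issued from $0$ have trivial holonomy. We write $\|\cdot\|_p$ for the norm of $L^p(\mathcal M,\tau)$, and $\mathsf n_\ell$ for the winding function of a loop $\ell$.

\begin{lemma}\label{le:field}
Let $2\le p<\infty$. In the free case, $p=\infty$ is also allowed.
\begin{enumerate}
\item In one copy of the field, a triangle $\ell$ of area $a$ satisfies $\tau h(\ell)=e^{-\lambda a/2}$ and $\|h(\ell)-1\|_p\le C\sqrt a$.
\item In one copy of the field, two triangles of diameter at most $d$, based at a common vertex, satisfy
\[\tau\big((h(\ell')-1)^*(h(\ell)-1)\big)=\lambda\int\mathsf n_{\ell'}\mathsf n_\ell+O(d^3).\]
\item Take $k$ disjoint discs centred on a line through $z$. Let $V_j$ be a polynomial in holonomies of loops contained in the $j$-th disc and based at its centre. Let $Y_j$ be its parallel transport to $z$ along the line. Then
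\[\Big\|\sum_j(Y_j-\tau Y_j)\Big\|_p\le C\sqrt k\max_j\|V_j\|_p.\]
\end{enumerate}
The constants are uniform in $N$ for $U(N)$, and remain bounded when $\lambda$ is decreased by rescaling the scalar product.
\end{lemma}
\begin{proof}
We use the inequality $\|\sum d_j\|_p^2\le(p-1)\sum\|d_j\|_p^2$ for martingale differences \cite{RX}.

In (1), $h(\ell)$ is distributed as the solution at time $a$ of $dU=U\,d\rho(B)-\frac\lambda2U\,da$. The claim follows, with a constant which depends only on $\lambda$ and $\|\rho(B_1)\|_p$. For $p=\infty$, use that the spectrum of the free unitary Brownian motion lies within distance $2\sqrt a$ of $1$ \cite{Biane}.

In (2), both holonomies are words of bounded length in independent (or free) lasso variables $h_F$, one for each face, with heat kernel laws \cite{Levy}. Hence $h(\ell)-1=\sum_F\mathsf n_\ell(F)(h_F-1)+O(d^2)$ in $L^2$, which gives the formula.

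In (3), each bounded face of the graph formed by the loops and the line lies in one disc. Fix the gauge along the line. The density then shows that the $Y_j$ are independent and invariant in law under conjugation. By Schur's lemma $\mathbf EY_j=\tau Y_j$, and the martingale inequality applies. For the master field the $Y_j$ are therefore free, and the case $p=\infty$ is Voiculescu's bound for sums of free centred variables \cite{Voi}.
\end{proof}

Fix a scale $\eps$. Let $\gamma$ be a path from $0$ to $w=w(\gamma)$. Let $\bar\gamma$ be $\gamma$ closed by a segment, and let $|\gamma|$ be its total length plus its number of segments. Set
\[\xi_\gamma(z)=\eps^{-1}\big(h(z+\eps\bar\gamma)-1\big).\]
The loop $\bar\gamma$ is a product of at most $|\gamma|$ triangles based at $0$, each in a single copy. Thus $\xi_\gamma$ is the sum of their contributions, up to $O(\eps|\gamma|^4)$ in $L^p$, and
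\begin{equation}\label{eq:xi}
\begin{gathered}
\|\xi_\gamma\|_p\le C|\gamma|^2,\qquad|\tau\xi_\gamma|\le C\eps|\gamma|^4,\\
\tau(\xi_{\gamma'}^*\xi_\gamma)=\lambda\sum_i\int\mathsf n_{\bar\gamma'^i}\mathsf n_{\bar\gamma^i}+O\big(\eps(|\gamma|+|\gamma'|)^6\big).
\end{gathered}
\end{equation}

\subsection{Transfer operators}
On $L^2(\R^2;L^2(\mathcal M))$, whose norm is written $\|\cdot\|$, define
\[T_\gamma\phi(z)=h(z+\eps\gamma)\,\phi(z+\eps w),\qquad\nabla_\gamma=\eps^{-1}(T_\gamma-1).\]
The $T_\gamma$ are unitary and multiply under concatenation. For the segment $[0,w]$ we write $T_w$ and $\nabla_w$, so that
\begin{equation}\label{eq:nabla}
\nabla_\gamma=\nabla_w+\xi_\gamma T_w.
\end{equation}

A \emph{step} is a measure $\mu$ on paths issued from $0$, of mass $|\mu|\in[1,4]$, with the following properties. It is invariant under reversal, $|\gamma|$ has an exponential moment, and $\int w\otimes w\,d\mu=2I$. Moreover, let $\Gamma_n$ be the concatenation of $n$ independent paths of law $\mu/|\mu|$, and let $S_n$ be its endpoint. Then $S_n$ has a density $p_n$, $p_1$ is bounded below on the unit disc, and
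\[\int(1+|y|)^j|\nabla^ip_n(y)|\,dy\le Cn^{(j-i)/2}\qquad(i\le2,\ 0\le j\le1,\ n\ge2).\]
To a step we associate
\[T=\frac1{|\mu|}\int T_\gamma\,d\mu,\qquad H=\frac{|\mu|}{\eps^2}(1-T)=\frac12\int\nabla_\gamma^*\nabla_\gamma\,d\mu,\qquad R=(H+1)^{-1}.\]

In the Yang--Mills case, rare large values of the field prevent estimates in operator norm, and we use the following substitute. Let $\|\phi\|_*^2=\int\|\phi(z)\|_\infty^2dz$. Both $T$ and $R$ are averages of the $T_\gamma$, so they are contractions for this norm. A \emph{test vector} is a vector with $\|f\|\le1$ and $\|f\|_*\le\eps^{-A}$, where $A$ is fixed but arbitrary. We write $x\lesssim y$ if $x\le C_{\eta,A}\,\eps^{-\eta}y$ for every $\eta>0$. For a multiplication operator $V$, H\"older's inequality gives
\[\|V\phi\|\le\sup_z\|V(z)\|_p\,\|\phi\|^{1-2/p}\|\phi\|_*^{2/p}.\]
Hence, if $\|V(z)\|_p\le C_pv$ for all $p$ and $z$, then $\|V\phi\|\lesssim v$ for test vectors.

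In the free case, every vector of norm at most $1$ is a test vector, and $x\lesssim y$ means $x\le Cy$. In both cases, $B\prec\delta$ means that $|\langle f',Bf\rangle|\lesssim\delta$ for all test vectors $f,f'$.

\begin{proposition}\label{prop:comp}
Let $\mu,\mu'$ be two steps. Set $\nu_n^i(\gamma)=\E[\mathsf n_{\overline{\gamma\Gamma_n}^{\,i}}-\mathsf n_{\overline{\Gamma_n}^{\,i}}]$, and define $\nu'^i_n$ in the same way from $\mu'$. For $n\ge2$, let $n_2=n^{40}$, $n_3=n_2^{40}$ and
\[c_n=\frac\lambda2\sum_i\int(\mu-\mu')(d\gamma)\int_{\R^2}\nu'^i_{n_3}(\gamma)\,\nu^i_{n_2}(\gamma).\]
Then $R'(H-H'-c_n)R\prec n^{-1/2}$, uniformly in $n\le\eps^{-10^{-5}}$.
\end{proposition}
\begin{proof}
Let $\phi=Rf$ and $\phi'=R'f'$, where $f,f'$ are test vectors. Then $\phi$ is a test vector, $\|H\phi\|\le1$ and $\langle\phi,H\phi\rangle\le1$. Error terms below are meant in the sense of $\lesssim$.

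\emph{Gradient bound.} By \eqref{eq:nabla}, $\int\|\nabla_w\phi\|^2p_1(w)\,dw\lesssim1$. For $|x|,|y|\le\frac12$, the same identity gives $\|\nabla_y\phi\|\le\|\nabla_x\phi\|+\|\nabla_{y-x}\phi\|+O(1)$. Average over $x$, and then cut long segments into short ones. We obtain
\begin{equation}\label{eq:grad}
\|\nabla_y\phi\|\lesssim1+|y|,\qquad\nabla_\gamma\phi=\nabla_w\phi+\xi_\gamma\phi+O(\eps|\gamma|^3).
\end{equation}

\emph{Expansion.} Let $2\le j\le n_3$. Since $\|T^j\phi-\phi\|\le j\eps^2$,
\[\nabla_\gamma\phi=\E[\nabla_{\gamma\Gamma_j}-\nabla_{\Gamma_j}]\phi+O(j\eps).\]
Apply \eqref{eq:grad} to both paths. The straight parts give $\int(p_j(y-w)-p_j(y))\nabla_y\phi\,dy$, which we expand to first order in $w$. This yields
\begin{equation}\label{eq:exp}
\nabla_\gamma\phi=w\cdot\Phi_j+\Xi_j(\gamma)\phi+O(|\gamma|^3j^{-1/2}),
\end{equation}
where
\[\Phi_j=-\int\nabla p_j(x)\,\nabla_x\phi\,dx,\qquad\Xi_j(\gamma)=\E[\xi_{\gamma\Gamma_j}-\xi_{\Gamma_j}].\]
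Here $\|\Phi_j\|\lesssim1$ and $\|\Xi_j(\gamma)\phi\|\lesssim j^2|\gamma|^2$.

The vector $\Phi_j$ varies slowly. Indeed $T_yT_x=(1+\eps\xi)T_{x+y}$, where $\xi$ comes from one triangle and $\|\xi\|_p\le C\sqrt{|x||y|}$. Since $\int\nabla p_j=0$,
\[T_y\Phi_j-\Phi_j=-\int\big(\nabla p_j(x-y)-\nabla p_j(x)\big)\nabla_x\phi\,dx-\int\nabla p_j(x)\,\xi\,T_{x+y}\phi\,dx.\]
Hence $\|T_y\Phi_j-\Phi_j\|\lesssim|y|^{1/2}j^{-1/4}$ for $|y|\le\sqrt j$. For larger $y$ this bound is trivial.

\emph{Averaging.} Let $V$ be $\xi_\gamma$ or $\xi_{\gamma'}^*\xi_\gamma$, and let $d$ be $|\gamma|$ or $|\gamma|+|\gamma'|$ accordingly. Let $y$ run over $k$ aligned points with spacing $3d$, starting from $0$. Average over $y$ the identity
\[\langle\psi,V\phi\rangle=\langle T_y\psi,(T_yVT_y^{-1})T_y\phi\rangle.\]
We replace $T_y\phi$ with $\phi$ and $T_y\psi$ with $\psi$, using the two regularity bounds above. Then Lemma \ref{le:field}(3) replaces the average of $T_yVT_y^{-1}$ with $\tau V$, with relative error $k^{-1/2}$. Take first $\psi=\Phi'_j$ and $k\simeq j^{1/4}$, and then $\psi=\phi'$ and $k\simeq\eps^{-2/3}$. With \eqref{eq:xi}, we get
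\begin{align}
|\langle\Phi_j',\xi_\gamma\phi\rangle|&\lesssim|\gamma|^4j^{-1/8},\label{eq:av1}\\
\langle\xi_{\gamma'}\phi',\xi_\gamma\phi\rangle&=\lambda\sum_i\int\mathsf n_{\bar\gamma'^i}\mathsf n_{\bar\gamma^i}\;\langle\phi',\phi\rangle+O(d^6\eps^{1/3}).\label{eq:av2}
\end{align}
The roles of $\phi$ and $\phi'$ can be exchanged.

\emph{Conclusion.} We have
\[\langle\phi',(H-H')\phi\rangle=\frac12\int\langle\nabla_\gamma\phi',\nabla_\gamma\phi\rangle\,(\mu-\mu')(d\gamma).\]
Expand $\nabla_\gamma\phi$ by \eqref{eq:exp} with $j=n_2$. This leaves two terms.

In $\langle\nabla_\gamma\phi',w\cdot\Phi_{n_2}\rangle$, expand $\nabla_\gamma\phi'$ with $j=n$. The part quadratic in $w$ integrates to $0$, because $\mu$ and $\mu'$ have the same second moments. By \eqref{eq:av1}, the rest is $O(n^4n_2^{-1/8}+n^{-1/2})$.

In $\langle\nabla_\gamma\phi',\Xi_{n_2}\phi\rangle$, expand $\nabla_\gamma\phi'$ with $j=n_3$. Up to $O(n_2^4n_3^{-1/8})$, only $\langle\Xi'_{n_3}\phi',\Xi_{n_2}\phi\rangle$ remains. By \eqref{eq:av2}, it contributes $c_n\langle\phi',\phi\rangle+O(n_3^6\eps^{1/3})$.
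\end{proof}

\subsection{The value of the constant}
Let $\sigma\in[\frac14,1]$ and $j_1,\dots,j_r\in\{2,4\}$. In one Brownian path of duration $\sigma$, inscribe for each $i$ the polygon $\gamma^i$ with $j_i$ sides, at equally spaced times. We call $\mu=\sigma^{-1}\mathrm{Law}(\gamma)$ a \emph{Brownian step}, and we set
\[\Lambda=g\sum_i\log\frac{j_i}{\sigma\eps^2}.\]
Since the $j_i$ are even, $T$ is the square of a self-adjoint contraction. Thus $0\le T\le1$.

\begin{lemma}\label{le:const}
For two Brownian steps, $c_n=\Lambda-\Lambda'+O(1/n)$.
\end{lemma}
\begin{proof}
We treat each $i$ separately and drop the index. Let $\theta_\gamma(x)$ be the real-valued winding of $\gamma$ around $x$, so that $\theta_\gamma=\mathsf n_{\bar\gamma}+\theta_{[0,w]}$.

By reflection symmetry, $\E\,\mathsf n_{\overline{\Gamma_j}}=0$. Hence $\nu_j(\gamma)-\mathsf n_{\bar\gamma}$ is the mean winding function of the triangle $(0,w,w+S_j)$. A point $x$ lies in this triangle if and only if $w+S_j-x$ lies in the cone spanned by $x$ and $x-w$. The angle of this cone is $2\pi|\theta_{[0,w]}(x)|$, and the orientation of the triangle is then the sign of $\theta_{[0,w]}(x)$. Comparing the law of $w+S_j-x$ with the isotropic law of $S_j$, we get
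\[|\nu_j(\gamma)(x)-\theta_\gamma(x)|\le C(|x|+|w|)j^{-1/2}.\]

For $|x|\ge2|\gamma|$, integrate the Gaussian density over the cone in polar coordinates. The radial integral is a function of $(x-w)/\sqrt j$ and of the angle. It is $O(e^{-c|x|^2/j})$, together with its first derivatives. Therefore, uniformly in $j$,
\[\nu_j(\gamma)(x)=w\cdot v_j(x)+O(|\gamma|^2|x|^{-2}),\qquad|v_j(x)|\le C|x|^{-1}.\]
The same holds for $\theta_\gamma$, with leading term $w\wedge x/(2\pi|x|^2)$. As the second moments of $\mu$ and $\mu'$ agree, the integrand in $c_n$ is $O(|x|^{-3})$ after integration in $\gamma$. Splitting at $|x|=n$, we find
\[c_n=\frac\lambda2\int dx\int\theta_\gamma(x)^2\,(\mu-\mu')(d\gamma)+O(1/n).\]

For a Brownian motion $X$, let
\[I(u)=\frac12\int_{|x|<u}\E\,\theta_{[0,X_1]}(x)^2\,dx=\frac1{2\pi}\log u+\text{const}+o(1).\]
The windings of the successive sides of $\gamma$ are martingale differences, again by reflection. If $\gamma$ has $j$ sides, scaling then gives $\frac12\int_{|x|<u}\int\theta_\gamma^2\,d\mu=I(u\sqrt{j/\sigma})+o(1)$. The lemma follows.
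\end{proof}

From now on, $\kappa=10^{-6}$. For two Brownian steps, we have proved that
\begin{equation}\label{eq:comp}
R'\big((H-\Lambda)-(H'-\Lambda')\big)R\prec\eps^{2\kappa}.
\end{equation}

\section{Brownian loops}\label{sec:brown}

This section proves Theorem \ref{th:1}. Consider first one loop, of duration $t$, whose root has density $\varphi$. Let $\eps^2=2^{1-n}t$. For $a\in\{0,1\}^r$, take the Brownian step with $\sigma=1$ and $j_i=2^{1+a_i}$, and set
\[P_u^{n,a}=(e^{\eps^2\Lambda}T)^{u/\eps^2},\qquad Y^{n,a}=4\pi t\int\varphi(z)\tr P^{n,a}_t(z,z)\,dz.\]
The kernel of $P_u^{n,a}$ is bounded in norm by $e^{u\Lambda}$ times the heat kernel. Note that $P^{n,(1,\dots,1)}=P^{n+1,0}$. The variable $Y^{n,a}$ depends on the $r$ copies of the field. It is the average over $X$ of the product, over $i\le r$, of the renormalised trace of the holonomy of $X^{n+a_i}$ in the $i$-th copy.

\begin{lemma}\label{le:Y}
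For all $p<\infty$, $\|Y^{n,a}-Y^{n,0}\|_{L^p}\le C\eps^{\kappa}$.
\end{lemma}
\begin{proof}
Write $P=P^{n,a}$ and $P'=P^{n,0}$. By \eqref{eq:comp}, $R'(P_{\eps^2}-P'_{\eps^2})R\prec\eps^{2+2\kappa}$. Since $0\le T\le1$,
\[\|(H+1)T^j\|\le1+\frac1{\eps^2(j+1)}.\]
A telescopic sum therefore gives $P_u-P_u'\prec\eps^{2\kappa}e^{u\Lambda}$ for each fixed dyadic fraction $u$ of $t$, the summation costing only a logarithm. Fix $u=2^{-q}t$, with $q\ge2$ so large that $e^{u\Lambda}\le C\eps^{-\kappa/4}$. Then
\[P_u-P'_u\prec\eps^{7\kappa/4}.\]

Sum this estimate over the scales between $\eps$ and $\eps^\eta$. A test vector at scale $\eps$ is a test vector at all these scales, with $A/\eta$ in place of $A$. At scale $\eps^\eta$, use the trivial bound on the norm. As $\eta$ is arbitrary, $P_u\prec1$ and $P'_u\prec1$. These operators have polynomially bounded norm for $\|\cdot\|_*$, so such bounds can be multiplied.

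Expand $P_u^{2^q}-P_u'^{\,2^q}$ telescopically, and rotate each term under the trace. Then $Y^{n,a}-Y^{n,0}$ becomes a finite sum of terms
\[4\pi t\int\tr(Q_1BQ_2)(z,z)\,dz,\qquad Q_1,Q_2\in\{P_u,P'_u\}.\]
Here $B$ contains one factor $\varphi$ and one factor $P_u-P_u'$, so $B\prec\eps^{7\kappa/4}$. The region $|z|>\log(1/\eps)$ is negligible, by the Gaussian bound. For fixed $z$, the integrand is $y=\int\tr(f_1^*Bf_2)$, where $f_i=Q_i(\cdot,z)$ and $\|f_i\|_*\le C\eps^{-\kappa/4}$.

Let $\mathcal O$ be the event $|y|>\eps^{9\kappa/8}$, and suppose that $\mathbf P(\mathcal O)\ge\eps^{A}$. Multiply $f_1$ and $f_2$ by $\mathbf 1_{\mathcal O}\mathbf P(\mathcal O)^{-1/2}$, and $f_1$ also by the phase of $y$. The bound on $B$ gives $\mathbf E[|y|\mid\mathcal O]\lesssim\eps^{5\kappa/4}$, which is impossible for small $\eps$. So $\mathbf P(\mathcal O)$ decays faster than every power of $\eps$. Since $y$ is polynomially bounded, the lemma follows.
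\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
Let $Y_i^{n,a}$ be associated with the loop $X_i$. By Lemma \ref{le:Y}, these variables converge geometrically fast in every $L^p$. For $r=1$, this is the statement in which $\mathbf E$ is replaced with $\E$.

The variable $\W_n$ is real, because the Chevalley involution of $G$ preserves the law of the field and conjugates all characters. By Fubini's theorem,
\[\E\prod_{j=1}^r\W_{n+a_j}=\mathbf E\prod_{i=1}^lY_i^{n,a}.\]
The right-hand side is independent of $a$ up to $O(2^{-\kappa n/2})$. For even $r$, the binomial formula then gives
\[\E(\W_{n+1}-\W_n)^r\le C2^{-\kappa n/2}.\]
This proves the convergence. The constant is uniform in $N$, and $\W_n$ converges boundedly as $N\to\infty$. The convergence for the master field and the exchange of limits follow.

It remains to prove positivity. By scaling, a small duration $t$ is equivalent to duration $1$ and coupling $\lambda t$, up to the factor $t^{-gt}$. The last bound is thus uniform for $t\le1$. Since $\W_n\to1$ as $t\to0$ for fixed $n$, we get $\E_t\W\to1$. Let $Z(t)=\E_t[\W]/4\pi t$. Before the limit, $\tau P_t^{n,0}(0,0)$ is log-convex in $t$, because $T\ge0$. Hence $Z\ge0$ and $Z(2t)^3\le Z(t)^2Z(4t)$, and $Z$ never vanishes.
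\end{proof}

\section{The Laplacian of the master field}\label{sec:lap}

From here on we are in the free case, and constants may depend on $\lambda$.

\subsection{The limiting operator}
Let $\mathcal S$ be the von Neumann algebra generated by the $T_\gamma$, inside $B(L^2(\R^2))\bar\otimes\mathcal M$. Let $Q$ be a unit square, and set
\[\TR A=(\operatorname{Tr}\otimes\tau)(\mathbf 1_QA\mathbf 1_Q),\qquad|A|_2^2=\TR(A^*A).\]
A translation of the plane and of the field, followed by a change of gauge, fixes every $T_\gamma$. Tiling the plane with squares, we deduce that $|A|_2=|A^*|_2$ on $\mathcal S$. So $\TR$ is a faithful normal trace on $\mathcal S$. It is preserved by conjugation with $e_k(z)=e^{ik\cdot z}$. We set
\[\Pi_k(A,B)=\TR(A\,e_kBe_{-k}),\qquad\text{so that}\quad|\Pi_k(A,B)|\le|A|_2|B|_2.\]

Let $H_\eps$ and $\Lambda_\eps=g\log(2/\eps^2)$ correspond to the Brownian step with $\sigma=1$ and two sides. For $\eps'\in[\eps/2,\eps]$, the operator $H_{\eps'}$ comes from a Brownian step at scale $\eps$. We have $\|(H_\eps+1)(H_\eps-\Lambda_\eps+i)^{-1}\|\le C\log(1/\eps)$, so \eqref{eq:comp} gives
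\begin{equation}\label{eq:res}
\|(H_\eps-\Lambda_\eps+i)^{-1}-(H_{\eps'}-\Lambda_{\eps'}+i)^{-1}\|\le C\eps^\kappa.
\end{equation}
Hence $H_\eps-\Lambda_\eps$ converges in the norm resolvent sense to a self-adjoint operator $\mathsf H$. We need not know that its domain is dense: functions of $\mathsf H$ are set to $0$ on the orthogonal complement.

The spectra of the two normal operators in \eqref{eq:res} are within $C\eps^\kappa$ of each other, and $H_\eps\ge0$. Thus $\min(0,\inf\spec(H_\eps-\Lambda_\eps))$ changes by $O(\eps^\kappa\log^2\eps)$ from one scale to the next. So these operators are uniformly bounded below.

It follows that $P_u^{n,0}\to e^{-u\mathsf H}$ in norm, when $u$ is a dyadic fraction of $t$. The convergence also holds for $|\cdot|_2$, since $P_u=P_{u/2}^2$ and $|P_{u/2}|_2$ is bounded by Theorem \ref{th:1}. We obtain
\[\frac1{4\pi t}\E_t[\W e^{ik\cdot X_u}]=\Pi_k(e^{-u\mathsf H},e^{-(t-u)\mathsf H}),\]
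first for dyadic $u/t$ and then by continuity. In particular $Z(t)=\TR e^{-t\mathsf H}$, and the spectrum of $\mathsf H$ is not empty.

Set $\zeta_*=-\inf\spec\mathsf H$. By faithfulness, this is the abscissa of convergence of the Laplace transform in Theorem \ref{th:2}. For $u\le1$ we have $|e^{-u\mathsf H}|_2\le Cu^{-1/2}$. We may therefore integrate, and for $\zeta>\zeta_*$,
\[F(\zeta,k)=\Pi_k(\mathsf G,\mathsf G),\qquad\mathsf G=(\mathsf H+\zeta)^{-1}.\]

\subsection{Horizontal and vertical steps}
Write $z=(z_0,z_1)$. Let $D_0,D_1$ be the skew-adjoint generators of parallel transport in the two coordinate directions. Define
\[f(p)=\eps^{-2}(1-e^{-\eps^2p^2}),\qquad\chi(p)=e^{-\eps^2p^2/2},\qquad K=-D_0^2+f(iD_1).\]
We also write $\chi$ for $\chi(iD_1)$. For a real number $s$, the bare squared mass, set
\[G_\eps(s)=\chi(K+s)^{-1}\chi,\qquad F_\eps(s,k)=\Pi_k(G_\eps(s),G_\eps(s)),\qquad U_\eps(s)=\TR\,G_\eps(s).\]

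Let $B=1-\eps^2D_0^2$, so that $\eps^2K=B-\chi^2$. For $s>0$, a Neumann series writes $(K+s)^{-1}$ as an integral of the $T_\gamma$ against a positive measure on rectilinear paths. Moreover $U_\eps(s)=\int_s^\infty|(K+s')^{-1}\chi|_2^2\,ds'$. Hence, for $s>0$, both $F_\eps$ and $U_\eps$ are integrals of $\tau h(\ell)$ against finite measures on rectilinear loops, which do not depend on the field. Comparing with the trivial field gives $U_\eps(1)\le C\log(1/\eps)$.

\begin{proposition}\label{prop:flight}
There is a constant $c_\infty$ with the following property. Let $s_\eps(\zeta)=\zeta-\Lambda_\eps+c_\infty$. For $\zeta'>\zeta>\zeta_*$, as $\eps\to0$ along powers of $2$,
\[F_\eps(s_\eps(\zeta),k)\to F(\zeta,k),\qquad U_\eps(s_\eps(\zeta))-U_\eps(s_\eps(\zeta'))\to\int_\zeta^{\zeta'}F(x,0)\,dx.\]
\end{proposition}
\begin{proof}
The operator $T'=\chi B^{-1}\chi$ comes from a step $\mu'$ made of three segments: Gaussian in direction $1$, two-sided exponential in direction $0$, and Gaussian again. The density bounds hold because $S_n$ is a Gaussian mixture with Gamma distributed variance. We compare $\mu'$ with the Brownian step of $H_\eps$.

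The gradient bound \eqref{eq:grad} only used $\langle\phi,(H+1)\phi\rangle\le2$, so $H'+1\le C(H_\eps+1)$. Take a vector near the bottom of the spectrum of $H_\eps$, which is $\Lambda_\eps+O(1)$. Jensen's inequality then gives $\|R'R\|\ge c/\log^2\eps$. The numbers $c_n$ do not depend on $\eps$. Applying Proposition \ref{prop:comp} to $n$ and $2n$, with $\eps=(2n)^{-10^5}$, we get
\[|c_n-c_{2n}|\le Cn^{-1/2}\log^2n.\]
So $c_{2^j}$ converges geometrically to some $c_\infty$. As in \eqref{eq:res}, $(H'+s)^{-1}=\mathsf G+O(\eps^\kappa)$ for $s=s_\eps(\zeta)$.

Take $\zeta_*<\zeta_1<\zeta$ and $s_1=s_\eps(\zeta_1)$. For small $\eps$ we have $H'+s_1\ge0$. Hence $(1-\eps^2s_1)\|T'\|\le1$, that is, $K+s_1\chi^2\ge0$. Since $0\le1-\chi^2\le\eps^2K$, it follows that $K+s\ge c>0$. It also follows that the forms $K+s$ and $K+s\chi^2$ agree up to a factor $1+O(\eps^2\log^2\eps)$. Now
\[\chi(K+s\chi^2)^{-1}\chi=T'(H'+sT')^{-1}=(H'+s)^{-1}+O(\eps).\]
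Thus $G_\eps(s)=\mathsf G+O(\eps^\kappa)$ in norm. Also $\TR\,G_\eps(s)\le C\log(1/\eps)\,U_\eps(1)\le C\log^2\eps$.

For positive operators, $|A-A'|_2^2\le\|A-A'\|\,\TR(A+A')$. Therefore $G_\eps(s_\eps)$ is Cauchy for $|\cdot|_2$ along powers of $2$, and the first limit follows.

Finally, $(1-\chi)^2\le\eps^2K$ gives $|(1-\chi)(K+s)^{-1}\chi|_2^2\le C\eps^2\log^3(1/\eps)$. Hence $-U_\eps'(s)=|(K+s)^{-1}\chi|_2^2$ converges to $F(\zeta,0)$. This quantity is monotone in $s$, so we may integrate.
\end{proof}

\section{A solvable problem}\label{sec:solv}

In this section $\eps$ is fixed. We introduce two auxiliary cutoffs, $L\ge1$ and $\delta>0$. Let $\varrho$ be the convolution square of a smooth, even, compactly supported probability density, and let $\varrho_\delta=\delta^{-1}\varrho(\cdot/\delta)$. Let $A$ be the stationary centred semicircular field with covariance
\[\varrho_\delta(z_0)\,C_L(z_1),\qquad C_L(x)=\tfrac{\lambda L}2e^{-|x|/L}.\]
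It is bounded. The operators $D_0=\partial_0+iA$ and $D_1=\partial_1$ define a holonomy $h_{L,\delta}$. We put
\[J(p)=\frac{\hat C_L(p)}{4\pi}=\frac g{p^2+L^{-2}}.\]

\begin{lemma}\label{le:axial}
For every rectilinear loop, $\lim_{L\to\infty}\lim_{\delta\to0}\tau h_{L,\delta}(\ell)=\tau h(\ell)$.
\end{lemma}
\begin{proof}
Replace $A$ with an $N\times N$ Hermitian Gaussian field, and allow a general spatial covariance $C(x,y)$. Expand the holonomy in iterated integrals and apply Wick's formula. Each pairing carries a factor $N^{-2\,\mathrm{genus}}$, and the pairings of genus $0$ give the semicircular value. The terms with $n$ pairs have total size at most $(c_\ell\sup|C|)^n/n!$, uniformly in $\delta$, the supremum being taken on the range of the loop. So the Wilson loop is within $O(N^{-2})$ of its semicircular value, and it is locally Lipschitz in $C$. Both bounds are uniform in $\delta$ and $N$.

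For fixed $N$, let $\delta\to0$. By the Wong--Zakai theorem, parallel transport along the line $z_1=x$ converges to the solution of $du_x=iu_x\circ dB_x$, where the $B_x$ are Brownian motions with covariance $C$. Hence the limit $\delta\to0$ also exists for $N=\infty$.

The gauge transformation by $u_0$ replaces $dB_x$ with $u_0\,d(B_x-B_0)\,u_0^{-1}$. There is no It\^o correction, since $\sum_a[e_a,e_a]=0$. By L\'evy's characterisation, this noise has the law of $d(B_x-B_0)$. Its covariance converges locally uniformly to $\frac\lambda2(|x|+|y|-|x-y|)$ as $L\to\infty$. This is the Yang--Mills field in the axial gauge \cite{Driver,GKS}. The uniform bounds allow us to exchange the limits in $L$ and $N$.
\end{proof}

For $s>0$, define $F_{\eps,L}$ and $U_{\eps,L}$ by the loop integrals of Section \ref{sec:lap}, with $\lim_\delta\tau h_{L,\delta}$ in place of $\tau h$. By dominated convergence, they tend to $F_\eps$ and $U_\eps$ as $L\to\infty$. They are completely monotone in $s$, because for $\delta>0$ the form $\Pi_k$ is nonnegative on pairs of positive operators.

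We need some notation. Given an even function $\omega$, bounded above and away from $0$, set
\[E=\omega\,(1+J*\omega^{-1}),\qquad\Delta(p,q)=\tfrac12\log\frac{\omega(p)}{\omega(q)}.\]
Write $k=(k_0,P)$. A subscript $1$ or $2$ means that a function is evaluated at $p_1=p$ or at $p_2=P-p$, and likewise for $q$. On $L^2(\R)$, define
\begin{align*}
\mathcal A\psi(p)&=(E_1+E_2)\psi(p)-2\int J(p-q)\cosh\Delta_1\cosh\Delta_2\,\psi(q)\,dq,\\
\mathcal B\psi(p)&=-2\int J(p-q)\sinh\Delta_1\sinh\Delta_2\,\psi(q)\,dq.
\end{align*}
Finally, let $w=\chi_1\chi_2/(2\sqrt{\omega_1\omega_2})$ and
\[\mathcal R=\begin{pmatrix}\mathcal A&\mathcal B\\\mathcal B&\mathcal A\end{pmatrix},\qquad\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad W=\begin{pmatrix}w\\w\end{pmatrix}.\]
The next equations are regularised forms of those derived formally in \cite{JLZ}.

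\begin{proposition}\label{prop:solve}
For $s$ large enough, depending on $\eps$ and $L$, there is an even continuous function $\omega=\sqrt s+O(1)$ which solves the gap equation
\begin{equation}\label{eq:gap}
\omega^2(1+J*\omega^{-1})-J*\omega=f+s,
\end{equation}
and for which
\begin{equation}\label{eq:BS}
U_{\eps,L}(s)=\frac1{4\pi}\int\frac{\chi^2}\omega,\qquad F_{\eps,L}(s,k)=\frac1{2\pi}\big\langle W,(\mathcal R-ik_0\sigma_3)^{-1}W\big\rangle.
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathsf b$ be the Fourier multiplier $\left(\begin{smallmatrix}f(p)+s&-ip_0\\-ip_0&1\end{smallmatrix}\right)$. The operator $\mathsf b-i\sigma_1A$ has strictly positive real part. Let $S$ be its inverse. The upper left entry of $S$ is $(K+s)^{-1}$.

Let $\mathsf E=\mathrm{id}\otimes\tau$ and $\eta(Y)=\mathsf E[\sigma_1AY\sigma_1A]$. For a small operator $V$ not depending on the field, $\mathsf g=\mathsf E(\mathsf b+V-i\sigma_1A)^{-1}$ satisfies the Dyson equation
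\[(\mathsf b+V+\eta(\mathsf g))\,\mathsf g=1.\]
Indeed, if $A$ is multiplied by a small coupling constant, this is the usual recursion on non-crossing pairings \cite{Speicher}. Both sides are real analytic in that constant. Differentiating at $V=0$, we find that $\Psi=\mathsf E[SVS]$ solves
\begin{equation}\label{eq:ladder}
\Psi=\mathsf g\,(V-\eta(\Psi))\,\mathsf g.
\end{equation}
We take for $V$ the matrix whose only nonzero entry is $\chi e_k\chi$, in the upper left corner. By stationarity, $\mathsf g$ and $\Psi e_{-k}$ are multipliers. On their symbols,
\[\eta(Y)(p_0,p)=2\iint J(p-q)\,\hat\varrho(\delta(p_0-q_0))\,\sigma_1Y(q_0,q)\sigma_1\,\frac{dq_0}{2\pi}\,dq.\]

\emph{The limit $\delta\to0$.} For this step only, multiply $\mathsf b$ on both sides by $\operatorname{diag}(s^{-1/4},s^{1/4})$. This operation preserves $\sigma_1$. For $s\ge\eps^{-2}$, it gives $|\mathsf b^{-1}|\le C/(\sqrt s+|p_0|)$. The inverse Fourier transform of $\mathsf b^{-1}$ in $p_0$ is uniformly bounded and has one-sided limits at $0$. Hence $\eta(\mathsf b^{-1})$ is bounded uniformly in $\delta$ and $s$, and it converges pointwise.

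The map $\Sigma\mapsto\eta((\mathsf b+\Sigma)^{-1})$ therefore preserves a fixed ball of bounded symbols, on which its Lipschitz constant is $O(s^{-1/2})$. Its fixed point is $\eta(\mathsf g)$, by continuity in the coupling constant. Each Picard iterate converges boundedly and pointwise as $\delta\to0$, by dominated convergence. So does the fixed point, and so does the Neumann series for \eqref{eq:ladder}. In the limit, $\hat\varrho$ is replaced with $1$ and the integral over $q_0$ is a principal value.

\emph{The limiting equations.} The limiting Picard iterates are diagonal, positive, even in $p$ and independent of $p_0$. Thus, in the original normalisation,
\[\mathsf g^{-1}=\begin{pmatrix}a(p)&-ip_0\\-ip_0&d(p)\end{pmatrix},\qquad a=f+s+J*\omega,\quad d=1+J*\omega^{-1},\quad\omega=\sqrt{a/d}.\]
This is \eqref{eq:gap}, and $E=\sqrt{ad}$. With $v_\pm=2^{-1/2}(\omega^{-1/2},\pm\omega^{1/2})^{\mathsf T}$, we have
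\[\mathsf g=\frac{v_+v_+^{\mathsf T}}{E-ip_0}+\frac{v_-v_-^{\mathsf T}}{E+ip_0},\]
which gives the formula for $U_{\eps,L}$.

Integrate \eqref{eq:ladder} over $p_0$. Only the products with poles in opposite half-planes survive, so
\[\int\Psi\,\frac{dp_0}{2\pi}=\psi_+\,v_+(p_1)v_-(p_2)^{\mathsf T}+\psi_-\,v_-(p_1)v_+(p_2)^{\mathsf T}.\]
We have $v_\pm(p)^{\mathsf T}\sigma_1v_\pm(q)=\pm\cosh\Delta$ and $v_\pm(p)^{\mathsf T}\sigma_1v_\mp(q)=\pm\sinh\Delta$. Equation \eqref{eq:ladder} thus becomes $(\mathcal R-ik_0\sigma_3)\psi=W$. Finally $F_{\eps,L}=\frac1{2\pi}\int w(\psi_++\psi_-)$.
\end{proof}

\section{Controlling the gap equation}\label{sec:gap}

\subsection{Following the solution}
For a solution of \eqref{eq:gap}, set
\[m=\omega(0),\qquad\varpi=\sqrt{f+m^2},\qquad\mathfrak l=1+\log\frac\varpi m,\qquad N_0=s+\int\frac{Jf}\omega.\]
The function $u=\sqrt f$ is $1$-Lipschitz and subadditive, and $|f''|\le2$. With $\bar m=m+1/\eps$, we have $\varpi(q)\asymp\min(m+|q|,\bar m)$.

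\begin{proposition}\label{prop:gap}
There are constants $m_1\ge1$ and $C$, independent of $\eps\le1$ and $L\ge1$, such that the following holds. The solution of Proposition \ref{prop:solve} extends to a real analytic family in $C_b(\R)$, indexed by $s\in[s_*,\infty)$. Along this family, $m$ increases from $m_1$ to $\infty$, and
\begin{enumerate}
\item $|\omega'|\le4$, $\ |\omega^2-\varpi^2|\le C\mathfrak l$ and $0.9\le\omega/\varpi\le1.1$;
\item $|N_0-m^2|\le C$ and $\big|s-m^2+2g\log(1+\frac1{\eps m})\big|\le C$;
\item $\mathcal R\ge\frac12(\omega_1+\omega_2)$ for every $P$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that a solution satisfies
\begin{equation}\label{eq:boot}
m\ge m_1,\qquad\tfrac12\le\omega/\varpi\le2,\qquad|\omega'|\le5.
\end{equation}
We show that it satisfies (1)--(3) if $m_1$ is large.

\emph{Linearisation.} Since $|\omega(p)-\omega(q)|\le C\min(|p-q|,\bar m)$,
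\[I(p):=\int J(p-q)\frac{(\omega(p)-\omega(q))^2}{\omega(q)^2}\,dq\le\frac Cm\le\omega(p).\]
The differential of the left-hand side of \eqref{eq:gap} is
\[\mathcal Jy(p)=2E(p)y(p)-\int J(p-q)\Big(1+\frac{\omega(p)^2}{\omega(q)^2}\Big)y(q)\,dq,\]
and $\mathcal J1=2\omega-I\ge\omega$. By a Neumann series, $\mathcal J$ has a positivity preserving inverse on $C_b(\R)$, and $\mathcal J^{-1}\omega\le1$.

The formula $\omega^2=a/d$ shows that $\omega\in C^1_b$, and that $\omega'$ depends continuously on $(\omega,s)$. By translation invariance $\mathcal J\omega'=f'$. As $|f'|\le2\varpi\le4\omega$, we get $|\omega'|\le4$.

The kernels of $\mathcal A\pm\mathcal B$ involve $2J\cosh(\Delta_1\pm\Delta_2)$, which is at most $J(\cosh2\Delta_1+\cosh2\Delta_2)$. Apply Schur's test to the $i$-th term, with the function $1/\omega_i$. It gives $\mathcal A\pm\mathcal B\ge\sum_i(\omega_i-I_i/2)$, which is (3).

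\emph{Maximum principle.} Let
\[\mathcal Lv(p)=\int J(p-q)\frac{v(q)-v(p)}{\omega(q)}\,dq.\]
This is a bounded Markov generator, and \eqref{eq:gap} reads
\begin{equation}\label{eq:max}
(1-\mathcal L)(\omega^2-f-N_0)=\mathcal Lf-\mathcal Lf(0).
\end{equation}
We claim that $\mathcal L\mathfrak l\le C/m^2$ and $|\mathcal Lf-\mathcal Lf(0)|\le C\mathfrak l$.

Fix $p$, and put $r=\varpi(p)$. On the region $|q-p|\le r/2$ we have $\omega\asymp r$. Subtract the first order Taylor term, which is odd in $q-p$. We see that this region contributes $O(1)$ to $\mathcal Lf(p)$ and $O(r^{-2})$ to $\mathcal L\mathfrak l(p)$. Elsewhere $(\mathfrak l(q)-\mathfrak l(p))/\omega(q)\le2/r$, and the first claim follows.

For the second claim, use $|f(q)-f(p)|\le\min(|p-q|,\bar m)(r+\varpi(q))$. If $|p|\ge\bar m$, then $r\asymp\bar m$, and both $\mathcal Lf(p)$ and $\mathcal Lf(0)$ are $O(1+\log(\bar m/m))$. If $|p|\le\bar m$, then $|p|\le Cr$, and the region $|q|\le2|p|+r$ contributes $O(\mathfrak l(p))$ to both. Outside this region,
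\[|J(p-q)-J(q)|\le Cr|q|^{-3},\qquad f(q)/\omega(q)\le2|q|,\qquad f(p)/\omega(q)\le2r.\]
So the remaining contribution to the difference is $O(1)$.

For $m_1$ large, $(1-\mathcal L)\mathfrak l\ge\mathfrak l/2$. As $(1-\mathcal L)^{-1}$ preserves positivity, \eqref{eq:max} gives $|\omega^2-f-N_0|\le C\mathfrak l$. At $p=0$ this is $|N_0-m^2|\le C$, and (1) follows. Moreover $1/\omega=1/\varpi+O(\mathfrak l/\varpi^3)$, so that $\int Jf/\omega=2g\log(\bar m/m)+O(1)$. This proves (2).

\emph{Continuation.} For very large $s$, the ratio $\omega/\varpi$ is close to $1$ and $I\le C\|J\|_1\le\omega$. Hence \eqref{eq:boot} holds. The analytic implicit function theorem continues the solution, with $\partial_s\omega=\mathcal J^{-1}1\in(0,2/m]$. The bounds (1) are strictly stronger than the last two conditions of \eqref{eq:boot}. We can therefore decrease $s$ until $m=m_1$. By (2), this happens at a finite value $s_*$.
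\end{proof}

We will use twice the following theorem of Landau \cite[Chapter II]{Widder}. The Laplace transform of a positive measure cannot be continued analytically through its abscissa of convergence.

\begin{corollary}\label{cor:IR}
Let $\zeta$ be large, $\eps$ small and $s=s_\eps(\zeta)$. Then $s>s_*+1$ and $m^2+2g\log m=\zeta+O(1)$, uniformly in $\eps$ and $L$. Moreover $U_\eps(s)$ and $F_\eps(s,k)$ are the limits, as $L\to\infty$, of the right-hand sides in \eqref{eq:BS}.
\end{corollary}
\begin{proof}
The first assertions follow from (2), since $\Lambda_\eps=2g\log(1/\eps)+O(1)$.

By (1) and (3), the right-hand sides in \eqref{eq:BS} are real analytic on $(s_*,\infty)$ and bounded uniformly in $L$. For large arguments they agree with completely monotone functions. By the theorems of Bernstein and Landau, they are Laplace transforms of positive measures on all of $(s_*,\infty)$. They are thus holomorphic and uniformly bounded on the half-plane $\{\operatorname{Re}s'>s-1\}$.

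On $(0,\infty)$ they converge to $U_\eps$ and $F_\eps$, which are analytic on a half-line containing $s$. Vitali's theorem concludes.
\end{proof}

\subsection{The energy of a fast particle}
Put $\mathcal E=E-\|J\|_1$. Averaging the two expressions $E=\omega d=a/\omega$, we find
\begin{equation}\label{eq:E}
\mathcal E=u+\frac{(\omega-u)^2+N}{2\omega},\qquad N(p)=s+\int J(p-q)\frac{(\omega(p)-\omega(q))^2}{\omega(q)}\,dq.
\end{equation}

\begin{lemma}\label{le:N}
If $m$ and $|p|$ are at most $\eps^{-1/2}$, then
\[N(p)=N_0-4g+O\Big(\sqrt{\tfrac m{m+|p|}}+\eps^{1/3}+L^{-1}\Big).\]
\end{lemma}
\begin{proof}
Let $p>0$. Replacing $J(x)$ with $g/x^2$ in $N$ and $N_0$ costs $O(1/L)$. The function $\omega-u$ is Lipschitz and bounded by $Cm$. Hence replacing $\omega$ with $u$ in the numerator of $N$ costs at most
\[C\int\min\Big(1,\frac m{|p-q|}\Big)\min\Big(1,\frac1{\eps|p-q|}\Big)\Big(\frac1{m+|q|}+\eps\Big)dq,\]
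which is within the stated error.

Let $\tilde u(q)=\operatorname{sgn}(q)u(q)$. It equals $\eps^{-1}$ times a fixed smooth function of $\eps q$, which is bounded together with its derivatives. Thus
\[\Big|\Big(\frac{\tilde u(p)-\tilde u(q)}{p-q}\Big)^2-\frac{f(q)}{q^2}\Big|\le\frac{C\eps p}{1+\eps^2q^2},\]
and this difference contributes $O(\eps p\log(1/\eps))$. Finally,
\[(u(p)-u(q))^2=(\tilde u(p)-\tilde u(q))^2-4u(p)u(q)\mathbf 1_{q<0}.\]
The last term contributes
\[-4g\int_0^\infty\frac{u(p)}{(p+q)^2}\,\frac{u(q)}{\omega(q)}\,dq.\]
We conclude with $u(p)=p(1+O(\eps))$ and $u/\omega=1+O(m/\varpi)$.
\end{proof}

\section{Large momentum}\label{sec:boost}

\subsection{The 't Hooft operator}
We use the change of variable of \cite{FLZ}, namely $v=\log\frac x{1-x}$. Let $\mathsf r(v)=1/(2\cosh\frac v2)$, so that $dx=\mathsf r^2dv$ and $\mathsf w\,dx=\mathsf r\,dv$.

\begin{lemma}\label{le:hooft}
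With $\hat\varphi$ the Fourier transform in $v$,
\begin{equation}\label{eq:form}
\frac\pi\lambda\langle\varphi,\mathcal H_\alpha\varphi\rangle=\int(\alpha+\pi\nu\tanh\pi\nu)|\hat\varphi(\nu)|^2\frac{d\nu}{2\pi}+\frac14\Big|\int\mathsf r\varphi\,dv\Big|^2.
\end{equation}
For $\alpha>0$, the form domain is $H^{1/2}_{00}(0,1)$, the space of functions in $H^{1/2}(\R)$ supported in $[0,1]$. The function $\mathsf w$ defines a bounded linear form on it, and $M_j^2\asymp j$.
\end{lemma}
\begin{proof}
If $y$ corresponds to $v'$, then $dx\,dy/(x-y)^2=dv\,dv'/(4\sinh^2\frac{v-v'}2)$ and
\[\frac{(x+y)(2-x-y)}{4\sqrt{x(1-x)y(1-y)}}=\cosh\frac{v-v'}2-\frac{(x-y)^2}4\mathsf w(x)\mathsf w(y).\]
The kernel $-\cosh\frac v2/(4\sinh^2\frac v2)$ is the derivative of $1/(2\sinh\frac v2)$, so its Fourier transform is $\pi\nu\tanh\pi\nu$. This gives \eqref{eq:form}. The form is therefore equivalent to the squared norm of $H^{1/2}(dv)$, that is, to
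\[\int_0^1\frac{|\varphi|^2dx}{x(1-x)}+\iint_{[0,1]^2}\frac{|\varphi(x)-\varphi(y)|^2}{(x-y)^2}\,dx\,dy.\]
This is the squared norm of $H^{1/2}_{00}$, the form domain of the square root of the Dirichlet Laplacian. The min-max principle gives $M_j^2\asymp j$.
\end{proof}

\subsection{A coercivity bound}
Fix $\zeta$ large and let $s=s_\eps(\zeta)$. By Corollary \ref{cor:IR}, $m$ is large and stays in a compact set. Let $P$ be large depending on $\zeta$, and let $\eps\le e^{-P}$. Define
\[V=m^2\Big(\frac1{\varpi_1}+\frac1{\varpi_2}\Big)+\big(u_1+u_2-u(P)\big),\qquad\mathsf k(p)=\min(1,(\eps p)^{-2}).\]
Both terms of $V$ are nonnegative, and $V\ge c/P$. We also have
\begin{equation}\label{eq:weight}
\frac1{V\varpi_1\varpi_2}\le\frac C{m^2P}\ \text{ everywhere},\qquad\frac1{V\varpi_1\varpi_2}\le\frac C{\varpi_1^3}\ \text{ for }|p|\ge3P.
\end{equation}
In particular $\int w^2/V\le C$. Write
\[\langle\psi,\mathcal A\psi\rangle=\int(\mathcal E_1+\mathcal E_2)|\psi|^2+\mathcal D(\psi)-\langle\psi,\mathcal K\psi\rangle,\qquad\mathcal D(\psi)=\iint J(p-q)|\psi(p)-\psi(q)|^2,\]
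where $\mathcal K$ has kernel $2J(\cosh\Delta_1\cosh\Delta_2-1)$.

\begin{lemma}\label{le:coer}
We have $\mathcal R-P\ge\frac15V+\mathcal D$, the right-hand side acting on each component. Moreover $\|w\|^2+\|\mathcal B\|\le CP^{-1}\log P$.
\end{lemma}
\begin{proof}
For $|p|\le\eps^{-1/2}$, Lemma \ref{le:N} gives $N\ge m^2-C$, so that $\mathcal E\ge u+m^2/(3\varpi)$. For all $p$ we have $N\ge s$, so that $\mathcal E\ge u-C\log(1/\eps)$. If $|p_1|$ or $|p_2|$ exceeds $\eps^{-1/2}$, the second term of $V$ is at least $c\eps^{-1/2}$. Since $P-u(P)\le\eps^2P^3$, we obtain in all cases
\[\mathcal E_1+\mathcal E_2-P\ge V/4.\]

The Lipschitz bound on $\omega$ gives
\[J|\sinh\Delta_1\sinh\Delta_2|\le\frac{C\,\mathsf k(p-q)}{\sqrt{(\varpi_1\varpi_2)(p)\,(\varpi_1\varpi_2)(q)}},\qquad J(\cosh\Delta-1)\le\frac{C\,\mathsf k(p-q)}{\sqrt{\varpi(p)\varpi(q)}\,(\varpi(p)+\varpi(q))}.\]
Since $\cosh\Delta-1\le|\sinh\Delta|$, these kernels dominate $\mathcal K$ and $\mathcal B$.

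By Schur's test and \eqref{eq:weight}, the first kernel is bounded as a form by $V$ times
\[C\sup_p\int\frac{\mathsf k(p-q)}{(V\varpi_1\varpi_2)(q)}\,dq\le\frac C{m^2}.\]
The second is bounded as a form by $C/\varpi$, because
\[\int\frac{\mathsf k(p-q)\,\varpi(q)^{-1/2}}{\varpi(p)+\varpi(q)}\,dq\le C\varpi(p)^{-1/2}.\]
These constants do not depend on $m$. So $\mathcal K$ and $\mathcal B$ are bounded by $Cm^{-2}V$, which proves the first claim when $\zeta$ is large. The second follows from $\int\mathsf k(p-q)(\varpi_1\varpi_2)(q)^{-1}dq\le CP^{-1}\log P$.
\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{prop:large}
For every large $\zeta$, there is a unique $\alpha(\zeta)>0$ such that, for all $k$,
\[F(\zeta,k)=\frac1{4\pi}\big\langle\mathsf w,(\mathcal H_{\alpha(\zeta)}+|k|^2)^{-1}\mathsf w\big\rangle.\]
It tends to infinity with $\zeta$, and $\frac\lambda\pi\alpha'(\zeta)=1-\lambda F(\zeta,0)$.
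\end{proposition}
\begin{proof}
\emph{Use of rotation invariance.} By its definition, $F(\zeta,k)=\mathcal F(|k|^2)$ for some function $\mathcal F$. Consider the even function
\[\Theta(\Omega)=\frac1{2\pi}\big\langle W,(\mathcal R-\Omega\sigma_3)^{-1}W\big\rangle.\]
By Corollary \ref{cor:IR} and Proposition \ref{prop:flight}, $\lim_\eps\lim_L\Theta(ik_0)=\mathcal F(k_0^2+P^2)$.

For $P=0$, Proposition \ref{prop:gap}(3) bounds $\Theta$ uniformly on a strip around the imaginary axis. So $\mathcal F$ is real analytic on $[0,\infty)$. For $P$ large, Lemma \ref{le:coer} bounds $\Theta$ uniformly on the strip $|\operatorname{Re}\Omega|<P+c/P$. By Vitali's theorem,
\[\lim_\eps\lim_L\Theta(\Omega)=\mathcal F(P^2-\Omega^2)\qquad(0\le\Omega\le P).\]

Now fix $k$, let $P\to\infty$ independently of it, and take $\Omega=\sqrt{P^2-|k|^2}$. Choose $\eps\le e^{-P}$ and $L\ge P$, depending on $P$, so that $\Theta(\Omega)\to F(\zeta,k)$. This can be done for finitely many values of $(\zeta,k)$ at once. Along a subsequence, $N_0-4g$ converges to a number $4g\alpha$. By Proposition \ref{prop:gap}(2), $\alpha$ is large when $\zeta$ is large.

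\emph{The second component is negligible.} We have $\mathcal A+\Omega\ge P$ and $\mathcal A-\Omega\ge c/P$. Take the Schur complement and use the bounds on $\|w\|$ and $\|\mathcal B\|$. This gives
\[2\pi\Theta(\Omega)=\langle w,(\mathcal A-\Omega)^{-1}w\rangle+o(1).\]

\emph{The first component.} Set $p=Px$, and define
\[\mathfrak q_P(\varphi)=2\langle\psi,(\mathcal A-\Omega)\psi\rangle\ \text{ for }\psi=\varphi(\cdot/P),\qquad\mathsf w_P=2Pw(P\,\cdot),\qquad V_P=PV(P\,\cdot).\]
Let $\varphi_P$ solve $\mathfrak q_P(\varphi_P,\cdot)=\langle\mathsf w_P,\cdot\rangle$. Then $4\pi\Theta(\Omega)=\langle\mathsf w_P,\varphi_P\rangle+o(1)$.

By Lemma \ref{le:coer}, both $\int V_P|\varphi_P|^2$ and the rescaled form $\mathcal D$ of $\varphi_P$ are bounded. We have $V_P\ge c$, and $V_P\to\infty$ outside $[0,1]$. The rescaled form $\mathcal D$ has kernel $g/((x-y)^2+(PL)^{-2})$, which tends to $g/(x-y)^2$. Hence, along a subsequence, $V_P^{1/2}\varphi_P$ converges weakly in $L^2(\R)$, and $\varphi_P$ converges weakly to some $\varphi\in H^{1/2}_{00}(0,1)$.

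Let $\phi\in C_c^\infty(0,1)$. By \eqref{eq:E}, Lemma \ref{le:N} and Proposition \ref{prop:gap}(1), locally uniformly on $(0,1)$,
\[2P(\mathcal E_1+\mathcal E_2-\Omega)\to\frac{4g\alpha}{x(1-x)}+|k|^2,\qquad\cosh\Delta_1\cosh\Delta_2\to\frac{(x+y)(2-x-y)}{4\sqrt{x(1-x)y(1-y)}}.\]
The rescaled operator of $\mathcal D$, applied to $\phi$, converges in $L^2(\R)$.

Consider next $\mathsf w_P$, and the rescaled operator $\mathcal K$ applied to $\phi$. Both converge pointwise on $(0,1)$. By the kernel bounds in the proof of Lemma \ref{le:coer}, both are at most $C\,\mathsf k(Px)P/\sqrt{\varpi_1\varpi_2}$. After division by $V_P^{1/2}$, \eqref{eq:weight} shows that they are bounded on $[-3,3]$, and that they tend to $0$ in $L^2$ outside. They therefore converge strongly in $L^2(\R)$, to limits supported in $[0,1]$.

We can thus pass to the limit in $\mathfrak q_P(\varphi_P,\phi)=\langle\mathsf w_P,\phi\rangle$, and in $\langle\mathsf w_P,\varphi_P\rangle$. Since $4g=\lambda/\pi$, we find $(\mathcal H_\alpha+|k|^2)\varphi=\mathsf w$ and $4\pi F(\zeta,k)=\langle\mathsf w,\varphi\rangle$.

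\emph{The parameter.} The quantity $\langle\mathsf w,\mathcal H_\alpha^{-1}\mathsf w\rangle$ is strictly decreasing in $\alpha$. Including $k=0$ among the chosen values, we see that $\alpha$ is determined by $F(\zeta,0)$.

For two values $\zeta<\zeta'$, with solutions $\omega$ and $\tilde\omega$,
\[\tilde N_0-N_0=\zeta'-\zeta+\int Jf\Big(\frac1{\tilde\omega}-\frac1\omega\Big).\]
Here $|\tilde\omega^{-1}-\omega^{-1}|\le C\varpi^{-2}$. Both $Jf$ and $g\chi^2$ are at most $C\mathsf k$, and both tend to $g$ almost everywhere. By dominated convergence we may replace $Jf$ with $g\chi^2$. By Corollary \ref{cor:IR} and Proposition \ref{prop:flight}, we can choose $\eps$ and $L$ so that the resulting integral tends to $-\lambda\int_\zeta^{\zeta'}F(x,0)\,dx$. This is the differential equation.
\end{proof}

\section{Conclusion of the proof}\label{sec:end}

Let $0<b<\pi/2$ and $\alpha=b\tan b$. Let $\mathsf g_b$ be the convolution kernel with symbol $(\alpha+\pi\nu\tanh\pi\nu)^{-1}$. For $\varkappa=\pi|k|^2/\lambda$, define in $L^2(dv)$
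\[Y_b=\mathsf r\,\mathsf g_b\,\mathsf r,\qquad y_b=\mathsf r\,(\mathsf g_b*\mathsf r),\qquad4\beta_\varkappa(b)=\langle\mathsf r,\mathsf g_b*\mathsf r\rangle-\varkappa\langle y_b,(1+\varkappa Y_b)^{-1}y_b\rangle,\]
where the brackets are bilinear. The last term of \eqref{eq:form} has rank one, so
\begin{equation}\label{eq:rank}
\frac1{4\pi}\big\langle\mathsf w,(\mathcal H_\alpha+|k|^2)^{-1}\mathsf w\big\rangle=\frac1\lambda\,\frac{\beta_\varkappa(b)}{1+\beta_\varkappa(b)}.
\end{equation}
Since $\hat{\mathsf r}(\nu)=\pi/\cosh\pi\nu$, we have $\beta_0=\beta$. The differential equation of Proposition \ref{prop:large} becomes $d\zeta/d\alpha=\frac\lambda\pi(1+\beta)$. Its solution is the function $\zeta(b)$ of Section 2, for some $\zeta_0$. So the formulas of Theorems \ref{th:2} and \ref{th:3} hold for $b$ close to $\pi/2$.

It remains to continue in $b$. The zeros of $\alpha\cosh y+y\sinh y$ are purely imaginary, since $-y^2$ is then an eigenvalue of a positive Robin problem on $[0,1]$. The only one with $0<\operatorname{Im}y\le\pi/2$ is $ib$. Moving the contour of integration to $\operatorname{Im}(\pi\nu)=\pi/2$, we get
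\[\mathsf g_b(v)=\frac{\cos^2b}{\pi(b+\sin b\cos b)}\,e^{-b|v|/\pi}+e^{-|v|/2}\mathsf h_\alpha(|v|).\]
Up to scaling, $\mathsf h_\alpha$ is the Fourier transform of $(\alpha+(x+\frac{i\pi}2)\coth x)^{-1}$. It is holomorphic in $\alpha$ near the real axis, with values in $L^2$.

This formula continues $\mathsf g_b$ to a complex neighbourhood $\mathcal U$ of $(-\pi/2,\pi/2)$. The only singularity is a simple pole at $0$, with constant polar part $1/(2\pi b)$. Since $|b|/\pi<1/2$, the decay of $\mathsf r$ compensates the growth of $\mathsf g_b$. Hence $\beta$, the vector $y_b\in L^2$ and the Hilbert--Schmidt operator $Y_b$ are meromorphic on $\mathcal U$. Moreover
\[\mathsf g_b-\mathsf g_{-b}=\frac{2\cos^2b}{\pi(b+\sin b\cos b)}\cosh\frac{bv}\pi,\qquad\int\mathsf r(v)e^{bv/\pi}dv=\frac\pi{\cos b}.\]
This gives the first identity of \eqref{eq:reflect}. The second follows from
\[\zeta'(b)=\frac\lambda\pi(1+\beta(b))\,\frac{b+\sin b\cos b}{\cos^2b}.\]

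\begin{proof}[Proof of Theorem \ref{th:2}]
Near $0$ we have $\beta\sim\pi/(8b)$, so $1+\beta\to-\infty$ as $b\uparrow0$. At $b=-\frac\pi2+\delta$, \eqref{eq:reflect} gives $1+\beta\sim\delta/(2\pi)>0$. Hence $b_c$ exists.

On $(b_c,\pi/2)$, the derivative $\zeta'$ is analytic and positive, including at $0$, where it equals $\lambda/4$. On the same interval, $\beta/(1+\beta)$ is analytic, and it tends to $+\infty$ at $b_c$. So the Laplace transform $4\pi F(\cdot,0)$ continues analytically to $(\zeta_c,\infty)$ and blows up at $\zeta_c$. By Landau's theorem, $\zeta_*=\zeta_c$ and the formula holds on the whole interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
The function $F(\zeta,k)$ is analytic in $\zeta>\zeta_c$, and \eqref{eq:rank} is analytic in $b\in(0,\pi/2)$. This proves \eqref{eq:main}.

Express $(1+\varkappa Y_b)^{-1}$ through regularised Fredholm determinants, treating the rank one polar part of $Y_b$ separately. The right-hand side of \eqref{eq:rank} becomes a quotient $\mathsf N/\mathsf D$ of holomorphic functions of $(b,\varkappa)\in\mathcal U\times\mathbb C$, with $\mathsf D\not\equiv0$. By analytic continuation,
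\[\mathsf D(b,\varkappa)\,F(\zeta(b),k)=\mathsf N(b,\varkappa)\qquad(b_c<b<\pi/2,\ k\in\R^2).\]
Fix $b_0$ in this interval, and take the largest power of $b-b_0$ which divides $\mathsf D$. The identity shows that it also divides $\mathsf N$. After division, $\mathsf D(b_0,\cdot)$ is not identically zero. So $F(\zeta(b_0),k)$ is a quotient of two entire functions of $|k|^2$.
\end{proof}

\end{document}
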